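\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\eps}{\varepsilon}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A complete invariant for generic surface homeomorphisms]{Generic surface homeomorphisms have\\ a complete numerical invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
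\keywords{Generic homeomorphism; Topological conjugacy; Complete invariant; Rigidity.}
\subjclass[2020]{Primary: 37C15, 37E30. Secondary: 03E15, 37C20.}

\begin{document}

\begin{abstract}
We prove that $C^0$-generic homeomorphisms of a closed surface are classified, up to topological conjugacy, by one real number modulo the rationals. On the sphere this cannot be improved to a real number. For area-preserving homeomorphisms we show that one real number does suffice, on every closed surface, and that two generic maps are conjugate as soon as one is a limit of conjugates of the other.
\end{abstract}

\maketitle

\section{Introduction}

The usual way to show that two dynamical systems are not conjugate is to find a number on which they disagree. For typical homeomorphisms of a compact manifold of dimension at least two, the natural candidates fail. K.~Yano \cite{Yano} showed that their topological entropy is infinite. The metric mean dimension of E.~Lindenstrauss and B.~Weiss \cite{LW} measures systems of infinite entropy, but M.~Carvalho, F.~Rodrigues and P.~Varandas \cite{CRV} proved that its upper version is generically equal to the dimension of the manifold. G.~Lacerda and S.~Roma\~na \cite{LR} obtained the same value in the conservative setting. This leaves open whether any number at all can tell generic homeomorphisms apart.

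\smallskip

The question is the $C^0$ case of S.~Smale's program \cite{Smale} of describing a residual set of systems by numerical and algebraic invariants. On the Cantor set there is nothing to describe, because one conjugacy class is residual \cite{KR}. On manifolds the features shared by generic homeomorphisms are well documented \cite{AHK}, whereas the general results on classification are negative. G.~Hjorth \cite{Hjorth} proved that the homeomorphisms of the square cannot be classified even by countable structures. For diffeomorphisms in dimension at least two, M.~Foreman and A.~Gorodetski \cite{FG} excluded complete numerical invariants, and B.~Peng \cite{Peng} excluded countable structures. These proofs use special families of maps, and what happens on a residual set is asked, for diffeomorphisms, in \cite[\S1.1]{Open}. In ergodic theory it does not help to discard a meager set: by a theorem of M.~Foreman and B.~Weiss \cite{FW}, no residual set of measure-preserving transformations is classifiable by countable structures.

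\smallskip

We show here that generic surface homeomorphisms can be classified, and that a single element of $\mathbb R/\mathbb Q$ is a complete invariant. On the sphere no real-valued invariant is complete. We know of no earlier complete numerical invariant on a residual set of homeomorphisms in dimension greater than one.

\smallskip

The classification comes from a rigidity property. For a generic $f$ there is $r>0$ such that, if $h$ moves points by less than $r$ and $hfh^{-1}$ is very close to $f$, then $h$ is very close to the identity. The difficulty is that $f$ has attractors and repellers nested at all scales. Orbits trapped in them never separate to distance $r$, so the hypothesis on $h$ seems to say nothing about them. We first get hold of $h$ at one place, by creating there more intersections between two basins than exist elsewhere, a quantity in the spirit of V.~Arnold's complexity of intersections \cite{Arnold}. We then carry this control along an arbitrary path, across the boundaries of attractors, using short arcs which are contracted alternately in the future and in the past. The arcs already under control form a gate through which the image of the next one has to pass. This is done in Sections~\ref{sec:gates} and~\ref{sec:perturb}.

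\smallskip

Our second subject is the group of area-preserving homeomorphisms. Continuous conjugacy invariants, such as the barcodes of \cite{LSV}, have been built in this setting with Floer theory. We prove by elementary means that a generic conjugacy class is determined by its closure, which gives a complete real-valued invariant. The proof uses a form of H.~Kato's continuum-wise expansiveness \cite{Kato}, whose relevance to generic surface homeomorphisms was found by A.~Artigue \cite{Artigue}. Its main step resembles M.~Handel's global shadowing of pseudo-Anosov maps \cite{Handel}. It is given in Section~\ref{sec:B}.

\section{Conjugacy and rigidity}\label{sec:def}

Let $S$ be a closed connected smooth surface, with a Riemannian distance $d$ and normalized area $\mu$. The group $\Homeo(S)$ and its subgroup $\Homeo(S,\mu)$ of area-preserving maps are Polish groups for uniform convergence. Put
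$$\|h\|=\max_{x\in S}d(h(x),x),$$
so that $\|h^{-1}\|=\|h\|$ and $\|hk\|\leqslant\|h\|+\|k\|$. A \emph{conjugacy between $f_1$ and $f_2$} is a homeomorphism $h$ with $hf_1=f_2h$. A \emph{continuum} is a non-empty compact connected set. Two compact sets are \emph{$\theta$-close} if their Hausdorff distance is less than $\theta$.

\begin{definition}
Let $r>0$. A homeomorphism $f$ is \emph{$r$-rigid} if for every $\eps>0$ it has a neighborhood $\cN$ such that every conjugacy $h$ between two members of $\cN$ with $\|h\|<r$ satisfies $\|h\|<\eps$.
\end{definition}

The $r$-rigid homeomorphisms form a $G_\delta$ set. We will use the following standard facts.
\begin{enumerate}
\item[(F1)] For every $\eps>0$ there is $\eta>0$ with this property. If $a_1,\dots,a_n$ are distinct, $b_1,\dots,b_n$ are distinct and $d(a_i,b_i)<\eta$ for all $i$, then some homeomorphism $\phi$ with $\|\phi\|<\eps$ sends each $a_i$ to $b_i$ \cite[Lemma 13]{NS}.
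\smallskip
\item[(F2)] Call \emph{cell} a point, an arc or a closed disk. By the Schoenflies theorem, a cell has a basis of neighborhoods which are open disks. A compactly supported homeomorphism of an open disk can send finitely many disjoint cells into prescribed non-empty open subsets, and can send any closed disk onto any other.
\smallskip
\item[(F3)] In a rectangle, a continuum joining the vertical sides meets every continuum joining the horizontal sides. Likewise, a closed set separating the vertical sides meets every closed set separating the horizontal sides. A continuum on which a continuous function takes the values $a<b$ has a subcontinuum with image exactly $[a,b]$.
\smallskip
\item[(F4)] In a chart, let $K=[-1,1]^2$ and $Q=[-3,3]^2$. A \emph{frame} is a union of four continua, one in each of the rectangles $\pm[1,3]\times[-3,3]$ and $[-3,3]\times\pm[1,3]$, joining its short sides. By (F3), every path from $K$ to $S\setminus Q$ meets every frame.
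\smallskip
\item[(F5)] A separable metrizable space which is a continuous open image of a Polish space is Polish \cite[Theorem 8.19]{Kechris}.
\smallskip
\item[(F6)] Let $E$ be a Borel equivalence relation with countable classes on a Polish space $Y$. There are a residual Borel set $Y_0$ and a Borel map $a\colon Y_0\to\{0,1\}^{\mathbb N}$ such that $y\,E\,y'$ if and only if $a(y)$ and $a(y')$ agree in all but finitely many places. Indeed, $E$ is hyperfinite on a residual Borel set \cite[Theorem 12.1]{KM}, and hyperfinite relations admit such a map \cite[Theorem 7.1]{DJK}.
\end{enumerate}

\section{Main results}

Our first result classifies generic homeomorphisms.

\begin{maintheorem}\label{thm:A}
Let $S$ be a closed connected surface. There are a residual set $\mathfrak R\subset\Homeo(S)$ and a continuous function $\Phi\colon\mathfrak R\to\mathbb R$ such that, for all $f,g\in\mathfrak R$,
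$$f\text{ and }g\text{ are topologically conjugate}\quad\Longleftrightarrow\quad\Phi(f)-\Phi(g)\in\mathbb Q.$$
If $S$ is the sphere, no residual set carries a real-valued Borel function whose level sets are the conjugacy classes in that set.
\end{maintheorem}

The regularity of $\Phi$ is what gives the statement its content, since the axiom of choice always provides some complete invariant. Neither this $\Phi$ nor the next one is a growth rate like the entropy. They are built from the list of basic open sets which contain a suitable conjugate of $f$.

\smallskip

For conservative maps the rationals disappear, even on the sphere.

\begin{maintheorem}\label{thm:B}
Let $S$ be a closed connected surface. There are a residual set $\mathfrak R_\mu\subset\Homeo(S,\mu)$ and a continuous function $\Phi\colon\mathfrak R_\mu\to\mathbb R$ such that, for $f,g\in\mathfrak R_\mu$, the following are equivalent:
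\begin{itemize}
\item[(a)] $f$ and $g$ are conjugate in $\Homeo(S,\mu)$;
\item[(b)] $h_kfh_k^{-1}\to g$ for some sequence $(h_k)$ in $\Homeo(S,\mu)$;
\item[(c)] $\Phi(f)=\Phi(g)$.
\end{itemize}
Moreover, for every sequence as in \emph{(b)} there are integers $m_k$ such that a subsequence of $(h_kf^{m_k})$ converges to a conjugacy between $f$ and $g$.
\end{maintheorem}

We do not know whether a real number suffices in Theorem~\ref{thm:A} when $S$ is not the sphere. Both proofs use that frames separate, and they say nothing in dimension three or more.

\section{Traps}

We begin with a perturbation which sends prescribed small sets into disjoint trapping regions, some in the future and some in the past. A \emph{system of walls} is a finite family of cells, each with a sign $\pm$, such that walls of the same sign are disjoint. Walls of opposite signs may cross. \emph{Traps} for a homeomorphism $g$ are pairwise disjoint compact sets $T_W$, one for each wall, such that
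\begin{equation}\label{eq:trap}
g^{\pm1}(W\cup T_W)\subset\inte T_W,\qquad\text{where $\pm$ is the sign of $W$.}
\end{equation}
This is an open condition on $g$.

\begin{lemma}\label{le:traps}
Let $\cW$ be a neighborhood of $f\in\Homeo(S)$. The following holds for every small enough $\eta>0$. Let $F$ be a closed set with $\eta/4$-dense complement, containing a system of walls of diameter less than $\eta$. For each wall $W$, of sign $\pm$, choose a \emph{guide} $x_W\in S$ with $d(x_W,W)<\eta$, and put $\mathcal O_W=\{f^{\pm j}(x_W):j\geqslant1\}$. Then some $g\in\cW$ has traps $T_W\subset S\setminus F$ such that $T_W$ lies in the $\eta$-neighborhood of $\mathcal O_W$, and $\{g^{\pm j}(x):j\geqslant1\}$ comes within $\eta$ of every point of $\mathcal O_W$ for each $x\in W$.
\end{lemma}

\begin{proof}
Take $n$ such that the first $n$ points of each $\mathcal O_W$ are $\eta/4$-dense in it. Choose pairwise disjoint small closed balls $B_{W,j}\subset S\setminus F$, for $1\leqslant j\leqslant n$, with $B_{W,j}$ inside the $\eta/2$-ball about $f^{\pm j}(x_W)$. Give them the sign of $W$ and set $T_W=\bigcup_jB_{W,j}$. We refer to the walls and the balls as pieces. In the list $W,B_{W,1},\dots,B_{W,n}$, the successor of a piece is the next one, and the successor of $B_{W,n}$ is a ball $B_{W,i}$ within $\eta$ of $f^{\pm(n+1)}(x_W)$.

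Enclose each piece $C$ in an open disk $C'$ of diameter less than $2\eta$, so that disks of the same sign are disjoint and the disk around a ball meets no other disk. Choose a point $a_C\in C'$ and a point $b_C$ in the interior of the successor of $C$, all these points being distinct. The distances $d(f^{\pm1}(a_C),b_C)$ tend to zero with $\eta$, uniformly in all the choices. By (F1) there is $g_0=\phi f$ with $g_0^{\pm1}(a_C)=b_C$ for every $C$, and $\|\phi\|$ tends to zero with $\eta$.

Let $s^\pm$ be a homeomorphism supported in the disks of sign $\pm$ which sends each piece $C$ of that sign into a very small neighborhood of $a_C$. Put
$$g=(s^-)^{-1}g_0\,s^+,\qquad\text{so that}\qquad g^{-1}=(s^+)^{-1}g_0^{-1}s^-.$$
Since $s^\mp$ is the identity on the balls of sign $\pm$, the map $g^{\pm1}$ sends each piece of sign $\pm$ into the interior of its successor. This gives the required properties, and $g\in\cW$ when $\eta$ is small.
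\end{proof}

Walls restrict every conjugacy, however bad its modulus of continuity.

\begin{lemma}\label{le:thin}
Suppose that $f_1$ and $f_2$ satisfy \eqref{eq:trap} for the same walls in $F$ and the same traps outside $F$. Let $h$ be a conjugacy between them, and $x$ a point of a wall $W$. There is an arc $\gamma$ from $x$ to $S\setminus F$ such that each of $\gamma$ and $h(\gamma)$ meets at most one wall with the sign of $W$.
\end{lemma}

\begin{proof}
Say the sign is positive. The $\omega$-limit set of $x$ under $f_1$ is invariant and lies in $T_W$. Take a point $y$ in it. For a suitable $j\geqslant1$ we can join $f_1^j(x)$ to $y$ by an arc $\sigma$ so short that each of $\sigma$ and $h(\sigma)$ meets at most one trap. Let $\gamma=f_1^{-j}(\sigma)$. This arc ends in $T_W$, and $h(\gamma)=f_2^{-j}(h(\sigma))$. The conclusion follows from \eqref{eq:trap}.
\end{proof}

The next lemma fixes the scale $r$ at which generic maps will be rigid.

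\begin{lemma}\label{le:U}
Every non-empty open subset of $\Homeo(S)$ contains a non-empty open set $\cU$ for which there are compact sets $A^+,A^-,D$ and $0<r<\diam S/10$ such that, for all $f\in\cU$:
\begin{itemize}
\item[(U1)] the $2r$-neighborhood of $f^{\pm1}(A^\pm)$ is contained in $A^\pm$;
\item[(U2)] the $4r$-neighborhood $V$ of $D$ is disjoint from $f^j(V)$ for all $j\neq0$;
\item[(U3)] some point of $D$ lies on the boundaries of both open sets $B^\pm=\bigcup_{j\geqslant1}f^{\mp j}(A^\pm)$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{le:traps} with a single wall, a small closed disk. On a smaller open set of maps this disk is disjoint from its iterates. Take a tiny square $D$ in its interior and apply the lemma again, with the left and right sides of $D$ as positive walls and the bottom and top sides as negative walls. Let $A^+$ and $A^-$ be the traps of the left and bottom sides. Then (U1) and (U2) hold for small $r$ on a small open set $\cU$, on which \eqref{eq:trap} persists. The set $B^+$ contains the left side and misses a neighborhood of the right side, so $\partial B^+$ separates them in $D$. Similarly $\partial B^-$ separates the bottom from the top. Now (F3) gives (U3).
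\end{proof}

\section{Gates}\label{sec:gates}

In this section we show how control of a conjugacy on three arcs gives control on a fourth one, located further along a path.

\begin{definition}
Given a homeomorphism $h$, a \emph{$\theta$-witness} for an arc $\alpha$ is an arc $\gamma$ such that both $\gamma$ and $h(\gamma)$ are $\theta$-close to $\alpha$.
\end{definition}

\subsection{Tracks and bands}

A \emph{track} is an open subset of $S$ with coordinates $(t,z)\in(-1,N+2)\times(-1,1)$. Its \emph{slabs} are
$$\Sigma_j=\{j-\tfrac13<t<j+\tfrac43\},\qquad 0\leqslant j\leqslant N.$$
Distinct slabs with indices of the same parity are disjoint. A \emph{$j$-arc} is a polygonal arc $\alpha\subset\Sigma_j$, with endpoints $(j,z_0)$ and $(j,z_1)$, which leaves each endpoint horizontally to the right and misses the two open horizontal rays going left from the endpoints.

For small $w>0$, thicken $\alpha$ to a \emph{band} in $\Sigma_j$ of width $10w$, with sides parallel to $\alpha$, extending $3w$ beyond its ends. Give the band coordinates $(x,y)\in R=[-3,13]\times[-5,5]$ in which $\alpha=[0,10]\times\{0\}$ and
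\begin{equation}\label{eq:coord}
(t,z)=(j+wx,\ z_0+wy)\ \text{ for }x\leqslant6,\qquad (t,z)=(j+w(10-x),\ z_1-wy)\ \text{ for }x\geqslant8.
\end{equation}
Thus nearly all the length of the band corresponds to $6\leqslant x\leqslant8$. Given $\theta>0$, for small $w$ we have:
\begin{equation}\label{eq:narrow}
\text{every continuum in $R$ meeting $\{x\leqslant1\}$ and $\{x\geqslant9\}$ is $\theta$-close to $\alpha$.}
\end{equation}

\subsection{The walls and the parents of an arc}

Assume $j\geqslant1$. The \emph{corridor} of $\alpha$ is $[-3,13]\times[-1,1]$. The \emph{walls of $\alpha$} are the following six disjoint cells, all of sign $(-1)^j$:
\begin{itemize}
\item the point $(-2,0)$;
\item the union of the top, left and bottom sides of the corridor;
\item the four segments $[-3,13]\times\{y\}$ with $y=\pm4,\pm5$.
\end{itemize}

Extend the coordinates $(x,y)$ to the track by the first formula in \eqref{eq:coord}, and put $\ell=1/w$, so that $x=-\ell$ is the line $t=j-1$. The \emph{parents} of $\alpha$ are three polygonal arcs $I,P,J$. The first two have the successive vertices
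\begin{align*}
I:\quad&(-\ell,6),\ (0,6),\ (0,-6),\ (-\ell,-6);\\
P:\quad&(-\ell,8),\ (4,8),\ (4,2),\ (3,2),\ (3,7),\ (-\ell-1,7),\\
&(-\ell-1,-7),\ (3,-7),\ (3,-2),\ (4,-2),\ (4,-8),\ (-\ell,-8).
\end{align*}
The arc $J$ is the translate of $I$ by $z_1-z_0$ in the $z$ direction. So $I$ and $J$ cross the band at the two ends of $\alpha$. The arc $P$ runs around the rectangle $[-\ell-1,3]\times[-7,7]$, which contains $I$, and leaves open only the segment $\{3\}\times(-2,2)$. This opening lies in the \emph{gate}
$$\Gamma=[2,5]\times[-3,3].$$

The parents stay within $O(w)$ of the two rays. Hence, for small $w$, they are disjoint $(j-1)$-arcs, $J$ is outside the above rectangle, $P$ misses the corridor, and $I$ and $J$ meet the band exactly in its cross-sections $\{x=0\}$ and $\{x=10\}$. For a finite family of disjoint $j$-arcs the endpoints have different heights. So, for small $w$, their bands are disjoint and all their parents are disjoint.

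\begin{lemma}\label{le:gate}
Fix $\alpha$, $\theta$ and $w$ as above. There is $\theta'>0$ with the following property. Let $f_1,f_2,h$ be as in Lemma~\ref{le:thin}, where $F$ contains the track and the walls include those of $\alpha$. If $I',J',P'$ are $\theta'$-witnesses for $I,J,P$, then $\alpha$ has a $\theta$-witness which meets $I'$.
\end{lemma}

\begin{proof}
If $\theta'$ is small, any arcs $\tilde I,\tilde J,\tilde P$ which are $\theta'$-close to $I,J,P$ satisfy:
\begin{itemize}
\item[(a)] $\tilde I\cap R\subset\{|x|<1\}$ and $\tilde J\cap R\subset\{|x-10|<1\}$, and each of these sets contains an arc from the top of $R$ to its bottom;
\item[(b)] $\tilde P$ misses the corridor;
\item[(c)] $\tilde P\cup\Gamma$ separates $\tilde I$ from $\tilde J$ in $S$.
\end{itemize}
For (a) and (b), note that each of the three arcs runs from end to end of a thin disk neighborhood of the corresponding parent. For (c), take a subarc of $\tilde P$ between points near $(3,2)$ and $(3,-2)$, and close it by a segment in $\Gamma$. This loop is homotopic, away from $\tilde I\cup\tilde J$, to the boundary of $[-\ell-1,3]\times[-7,7]$. So it winds once around $\tilde I$ and does not wind around $\tilde J$. The winding number, extended by zero outside the track, is locally constant off the loop.

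Apply Lemma~\ref{le:thin} to the wall $(-2,0)$. The resulting arc meets no other wall of $\alpha$ and leaves the track, so an initial part of it runs inside the corridor up to $x=13$. By (a), this part contains an arc $\gamma$ from $I'$ to $J'$ which meets $I'\cup J'$ only at its endpoints. By (b), $\gamma$ misses $P'$.

The arc $h(\gamma)$ joins $h(I')$ to $h(J')$ and misses $h(P')$. By (c) it passes through the gate. Follow it from there in either direction, and suppose that it reaches the boundary of $[-1,11]\times[-5,5]$. If it first does so at $y=\pm5$, it has met two walls of the same sign, contrary to Lemma~\ref{le:thin}. If it first does so at $x=-1$ or $x=11$, then by (a) and (F3) it has met $h(I')\cup h(J')$ at a point which is not an endpoint, contrary to the choice of $\gamma$. Hence $h(\gamma)\subset R$. By (a) and \eqref{eq:narrow}, both $\gamma$ and $h(\gamma)$ are $\theta$-close to $\alpha$.
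\end{proof}

\section{A $C^0$-perturbation along arcs}\label{sec:perturb}

Throughout this section $\cU,A^\pm,D,V$ and $r$ are as in Lemma~\ref{le:U}.

\begin{proposition}\label{prop:arc}
Let $\beta\subset S$ be a smooth arc and $\eps>0$. Every non-empty open set $\cW\subset\cU$ contains a non-empty open set $\cN$ with the following property. If $h$ is a conjugacy between members of $\cN$ and $\|h\|<r$, then there is a continuum $\eps$-close to $\beta$ all of whose points are moved less than $\eps$ by $h$.
\end{proposition}

\begin{proof}
Fix $f\in\cW$ and a point $o\in D$ given by (U3) for $f$. Choose a neighborhood $\cW'$ of $f$ and $0<\eta<\min\{\eps,r\}$ so that Lemma~\ref{le:traps} applies to $\cW'$ and $\eta$, and so that $\phi g\in\cW$ whenever $g\in\cW'$ and $\|\phi\|<\eta$.

\medskip

\noindent\textbf{Step 1: The arcs.}
Prolong $\beta$ to a smooth arc starting very near $o$. A thin neighborhood of it is a track whose slabs have diameter less than $\eta$, with $\Sigma_0$ inside the $\eta/2$-ball about $o$, and with $\beta=[a,b]\times\{0\}$ for some $2\leqslant a<b\leqslant N-1$. We take it so thin that its closure $F$ has $\eta/4$-dense complement.

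Start from one $N$-arc and proceed downwards. Given the finite family of disjoint $j$-arcs, choose $\theta_j>0$ so that their $\theta_j$-neighborhoods lie in $\Sigma_j$. If $j<N$, require also that $\theta_j$ serves as $\theta'$ in Lemma~\ref{le:gate} for all the $(j+1)$-arcs. Then choose disjoint bands satisfying \eqref{eq:narrow} with $\theta=\theta_j$. If $j\geqslant1$, the parents of the $j$-arcs form the next family.

\medskip

\noindent\textbf{Step 2: The walls.}
For $j\geqslant1$ we use the walls of the $j$-arcs, with arbitrary guides. The band of each $0$-arc receives three positive walls: its \emph{core} $\{y=0\}$ and its two \emph{banks} $\{1\leqslant\pm y\leqslant5\}$. In this band we also mark four \emph{zones}
$$Z=(c,c+1)\times(-5,5),\qquad c=-2,\ 0,\ 9,\ 11,$$
and declare two points of each zone to be negative walls. If the band is narrow, the zones miss $\Sigma_1$. Walls of the same sign are then disjoint.

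By (U3) we can choose guides near $o$ as follows: in $B^+$ for the banks, outside $B^+$ for the cores, and one in $B^-$ and one outside $B^-$ for the two points of each zone. Let $g\in\cW'$ be given by Lemma~\ref{le:traps}, and define
$$\tau^\pm(p)=\inf\{j\geqslant1:g^{\pm j}(p)\in A^\pm\}\in\mathbb N\cup\{\infty\}.$$
By (U1), the set $\{\tau^\pm\leqslant j\}=g^{\mp j}(A^\pm)$ is closed and lies in the interior of $\{\tau^\pm\leqslant j+1\}$.

If the guide of a wall $W$ is in $B^\pm$, then $\mathcal O_W$ meets $f^{\pm1}(A^\pm)$, so $\tau^\pm$ is finite on $W$ by (U1). If the guide is outside $B^\pm$, then $T_W$ lies within $\eta$ of $S\setminus A^\pm$. By (U1) it misses $g^{\pm1}(A^\pm)$, so $\tau^\pm=\infty$ on $W$. Thus, for some integer $M$,
\begin{equation}\label{eq:banks}
\tau^+\leqslant M\ \text{ on the banks},\qquad\tau^+=\infty\ \text{ on the cores},
\end{equation}
and $\tau^-$ takes both a finite and an infinite value in each zone. From now on we discard the point walls in the zones.

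\medskip

\noindent\textbf{Step 3: The ladders.}
We will replace $g$ by $\phi g$, with $\phi$ supported in the zones. The new map is in $\cW$ and still satisfies \eqref{eq:trap}. By (U2), on $V$ this operation leaves $\tau^+$ unchanged and replaces $\tau^-$ by $\tau^-\circ\phi^{-1}$. We do it in two rounds and keep the notation $g,\tau^\pm$.

Assign a large integer $L=L_Z$ to each zone $Z$, any two of them differing by at least $10$. Join in $Z$ a point where $\tau^-<L$ to a point where $\tau^-=\infty$ by an arc. Keep the part from its last point in $\{\tau^-\leqslant L-1\}$ to the next point outside $\inte\{\tau^-\leqslant L+4\}$. A thin closed disk neighborhood of this part satisfies $L-1\leqslant\tau^-\leqslant L+5$, and its interior meets both open sets $\inte\{\tau^-\leqslant L\}$ and $\{\tau^->L+3\}$. In the first round we use (F2) to move this disk onto
$$Z^0=[c+\tfrac13,c+\tfrac23]\times[-2,2].$$

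For each zone $Z$ and $0\leqslant i\leqslant3$, consider the open set
\begin{equation}\label{eq:O}
O_i=\big\{p\in S:\ d(p,D)<(4-i)r,\quad\tau^+(p)>M+i,\quad\tau^-(p)>L_Z+i\big\}.
\end{equation}
We have $\overline{O_{i+1}}\subset O_i$. By compactness, $O_2\setminus Z$ is covered by finitely many components of $O_1\setminus Z^0$, say $q_Z$ of them.

The second round is supported in the interiors of the rectangles $Z^0$. It does not change the sets $O_i\setminus Z^0$ attached to any zone $Z$. Indeed, by the spacing of the integers $L$, the condition $\tau^->L_Z+i$ holds everywhere or nowhere on the rectangle of any other zone. So the numbers $q_Z$ remain valid. Fix any $m>\max_Zq_Z$. In the interior of each $Z^0$ take $2m+1$ vertical segments from $y=-1$ to $y=1$, and call them alternately \emph{rungs} and \emph{markers}, beginning and ending with a rung. By (F2) we can arrange that
\begin{equation}\label{eq:rungs}
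\tau^-\leqslant L_Z\ \text{ on the rungs},\qquad\tau^->L_Z+3\ \text{ on the markers}.
\end{equation}
This completes the construction of $g$.

\medskip

\noindent\textbf{Step 4: Witnesses for the $0$-arcs.}
Put $n=M+\max_ZL_Z+5$. Let $\cN\subset\cW$ be an open neighborhood of $g$ whose members satisfy \eqref{eq:trap} and have their $j$th iterates within $r/2$ of $g^j$ for $|j|\leqslant n$. Let $h$ be a conjugacy between two members of $\cN$ with $\|h\|<r$, and let $k$ denote either $h$ or $h^{-1}$. Then $d(g^j(k(p)),g^j(p))<2r$ for all $p$ and $|j|\leqslant n$. By (U1),
\begin{equation}\label{eq:levels}
\tau^\pm(p)>j+1\ \Longrightarrow\ \tau^\pm(k(p))>j\qquad(j<n),\qquad\text{and so}\qquad k(O_{i+1})\subset O_i.
\end{equation}

\smallskip

\noindent\textbf{Claim}: \emph{Let $\gamma$ be an arc in the band of a $0$-arc which joins the two vertical sides of a zone $Z$, and on which $\tau^+>M+3$. Then $k(\gamma)$ meets $Z$.}

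\smallskip

The arc $\gamma$ misses the banks, so it meets the $m$ markers, at points $p_1,\dots,p_m\in O_3$. Each $p_i$ is surrounded by two rungs and two segments of the banks, and these miss $O_0$ by \eqref{eq:banks} and \eqref{eq:rungs}. So the $p_i$ lie in different components of $O_0$. By \eqref{eq:levels}, applied to $k$ and to $k^{-1}$, the points $k(p_i)$ belong to $O_2$ and lie in different components of $O_1$. At most $q_Z<m$ of them can be outside $Z$. This proves the claim.

\smallskip

Let $\alpha=[0,10]\times\{0\}$ be a $0$-arc. By the claim, $h(\alpha)$ meets the zones with $c=0$ and $c=9$. By \eqref{eq:levels} we have $\tau^+>M+3$ on $h(\alpha)$, so this arc misses the banks. If it left the band, it would do so through an end, after crossing the zone with $c=-2$ or the one with $c=11$. The claim for $k=h^{-1}$ would then show that $\alpha$ meets that zone, which is false. So $h(\alpha)$ lies in the band, and by \eqref{eq:narrow} the arc $\alpha$ is its own $\theta_0$-witness.

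\medskip

\noindent\textbf{Step 5: The induction.}
By Lemma~\ref{le:gate}, we can choose successively for $j=1,\dots,N$ a $\theta_j$-witness for each $j$-arc, meeting the witness chosen for its parent $I$. Starting from the $N$-arc and following these parents, we get arcs $\gamma_N,\dots,\gamma_0$ such that consecutive ones meet and $\gamma_j\cup h(\gamma_j)\subset\Sigma_j$. Their union is a continuum joining $\Sigma_0$ to $\Sigma_N$, and $h$ moves its points less than $\eta$. By (F3) it has a subcontinuum on which $t$ ranges exactly over $[a,b]$. This subcontinuum is $\eps$-close to $\beta$.
\end{proof}

\begin{theorem}\label{th:rigid}
The $r$-rigid homeomorphisms form a dense $G_\delta$ subset of $\cU$.
\end{theorem}

\begin{proof}
Fix $0<\eps<r$. Cover $S$ by the squares $K=[-1,1]^2$ of finitely many smooth charts in which $O=(-5,5)^2$ has diameter less than $\eps$ and connected complement. Apply Proposition~\ref{prop:arc} successively, with a much smaller error, to the segments $\{\pm2\}\times[-4,4]$ and $[-4,4]\times\{\pm2\}$ of all these charts. In any non-empty open subset of $\cU$ we obtain a non-empty open set $\cN$ with the following property: for every conjugacy $h$ between members of $\cN$ with $\|h\|<r$, each chart contains a frame $C$, disjoint from $K$, such that $h(C)\subset O$.

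Let $\Omega$ be the component of $S\setminus C$ containing $K$. By (F4), $\Omega\subset O$. The set $h(\Omega)$ is a component of $S\setminus h(C)$, so it either lies in $O$ or contains $S\setminus O$. The latter is impossible, since $\diam h(\Omega)\leqslant3r$ and $\diam S>10r$. Thus $h(K)\subset O$ in every chart, and $\|h\|<\eps$. Baire's theorem, applied with a sequence $\eps\to0$, ends the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}

\subsection{Construction of the invariant}

We use rigidity to reduce conjugacy to a relation with countable classes. Reductions of this kind are familiar for Polish group actions (cf.\ \cite{KMPZ}), but we give the argument in full.

By Lemma~\ref{le:U} and Theorem~\ref{th:rigid}, there are pairwise disjoint open sets $\cN_i$ with dense union, and numbers $r_i>0$, with two properties. The $r_i$-rigid maps are dense in $\cN_i$, and every conjugacy $h$ between members of $\cN_i$ with $\|h\|<r_i$ satisfies $\|h\|<r_i/3$. Write $f\approx g$ if $f$ and $g$ lie in the same $\cN_i$ and have such a conjugacy. This is an equivalence relation on $\bigcup_i\cN_i$. The saturation $[\cB]$ of an open set $\cB$ is open, and its closure in $\bigcup_i\cN_i$ is saturated.

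Let $X_0$ be the set of maps which belong to some $\cN_i$ and are $r_i$-rigid. It is saturated too. Indeed, suppose that $f\in X_0$ and that $f\approx hfh^{-1}$ with $\|h\|<r_i/3$. If $k$ is a conjugacy between maps near $hfh^{-1}$ with $\|k\|<r_i$, then $h^{-1}kh$ is a conjugacy between maps near $f$ with $\|h^{-1}kh\|<r_i$. So $h^{-1}kh$ is close to the identity, and hence so is $k$.

Fix a countable basis $(\cB_n)$ of $\bigcup_i\cN_i$, and let $X$ be $X_0$ minus the boundaries of the sets $[\cB_n]$. Then $X$ is a saturated dense $G_\delta$ set. The map
$$\pi\colon X\to\{0,1\}^{\mathbb N},\qquad\pi(f)_n=1\iff f\in[\cB_n],$$
is continuous and constant on $\approx$-classes.

\begin{lemma}\label{le:pi}
If $f,g\in X$ and $\pi(f)=\pi(g)$, then $f\approx g$.
\end{lemma}

\begin{proof}
Each of the two maps is in the closure of the $\approx$-class of the other. So they lie in the same $\cN_i$, and there are $h_k$ and $h'_l$ of norm less than $r_i/3$ with $h_kfh_k^{-1}\to g$ and $h'_lg(h'_l)^{-1}\to f$. Since $g$ is $r_i$-rigid, $\|h_kh_{k'}^{-1}\|\to0$ as $k,k'\to\infty$. Hence $(h_k)$ converges uniformly to a continuous surjection $h$ with $hf=gh$.

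Given $\eps>0$, take an open neighborhood of $f$ as in the definition of rigidity, and fix $l$ such that it contains $h'_lg(h'_l)^{-1}$. For large $k$, the map $h'_lh_k$ is a conjugacy between $f$ and a member of this neighborhood, so $\|h'_lh_k\|<\eps$. Letting $k\to\infty$, we see that the fibers of $h$ have diameter at most $2\eps$. So $h$ is a homeomorphism, and $\|h\|\leqslant r_i/3$.
\end{proof}

Let $Y=\pi(X)$. Since $\pi(\cB_n\cap X)=\{y\in Y:y_n=1\}$, the map $\pi\colon X\to Y$ is open, and $Y$ is Polish by (F5). By Lemma~\ref{le:pi}, there is an equivalence relation $E$ on $Y$ such that $\pi(f)\,E\,\pi(g)$ if and only if $f$ and $g$ are conjugate.

\begin{lemma}
The relation $E$ is Borel and its classes are countable.
\end{lemma}

\begin{proof}
Let $k$ range over a countable dense subset of $\Homeo(S)$. Call $(k,n)$ admissible if $k\cB_nk^{-1}$ lies in one $\cN_i$ and conjugation by $k$ sends $\approx$-equivalent members of $\cB_n$ to $\approx$-equivalent maps. In that case $X'=\cB_n\cap X\cap k^{-1}Xk$ is a $G_\delta$ set, saturated relative to $\cB_n$. So $\pi|_{X'}$ is open onto its image, which is therefore Polish, and $\pi(f)\mapsto\pi(kfk^{-1})$ is a well-defined continuous map on $\pi(X')$. Its graph is a Borel subset of $E$.

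These countably many graphs cover $E$. Indeed, if $f,g\in X$ are conjugate, any $k$ close enough to a conjugacy satisfies $kfk^{-1}\approx g$. By the rigidity of $f$, the pair $(k,n)$ is admissible for every small enough $\cB_n$ containing $f$.
\end{proof}

Take $Y_0$ and $a$ from (F6). The set $\pi^{-1}(Y_0)$ is residual because $\pi$ is continuous and open. On it define
$$\Phi(f)=\sum_{n\geqslant1}\frac{a(\pi(f))_n}{n!}.$$
A series $\sum e_n/n!$ with $e_n\in\{-1,0,1\}$ is rational exactly when $e_n=0$ for all large $n$. (If it is rational, then for all large $N$ the number $N!\sum_{n>N}e_n/n!$ is an integer of modulus less than one.) So $f$ and $g$ are conjugate if and only if $\Phi(f)-\Phi(g)\in\mathbb Q$. Being Borel, $\Phi$ is continuous on a smaller residual set $\mathfrak R$. This proves the first statement of Theorem~\ref{thm:A}.

\subsection{The sphere}

E.~Glasner and B.~Weiss \cite{GW} proved that the open subgroup $\Homeo_+(S^2)$ of orientation-preserving maps has a dense conjugacy class. By the topological zero--one law, a real-valued Borel invariant defined on a residual set is constant on a residual subset of $\Homeo_+(S^2)$. If the invariant were complete, one conjugacy class would be residual there. We show that this is impossible.

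Take $\cU\subset\Homeo_+(S^2)$ as in Lemma~\ref{le:U}. Countably many sets $\{h:\|hk^{-1}\|<r/2\}$ cover the group, and they divide the residual class into countably many pieces. One piece is dense in a non-empty open set $\cW\subset\cU$. Fix $f'\in\cW$ in that piece. Then every member of $\cW$ is a limit of maps $hf'h^{-1}$ with $\|h\|<r$.

Perform Steps 1--3 of Proposition~\ref{prop:arc} in $\cW$ and fix a zone $Z$. The integers $M$ and $L_Z$ are chosen before $m$. For every large $m$, the resulting $g\in\cW$ has $m$ points of $O_3$ in different components of $O_0$, namely the points where the core meets the markers. Define $O'_i$ by \eqref{eq:O} with $f'$ in place of $g$. These sets do not depend on $m$. If $\|h\|<r$ and $hf'h^{-1}$ is close enough to $g$, then $d(g^j(h(p)),(f')^j(p))<2r$ for all $p$ and $|j|\leqslant M+L_Z+5$. By (U1), $h^{-1}(O_3)\subset O'_2$ and $h(O'_1)\subset O_0$. So at least $m$ components of the open set $O'_1$ meet its compact subset $\overline{O'_2}$. This fails for large $m$, and Theorem~\ref{thm:A} is proved.\qed

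\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

In this section all homeomorphisms preserve $\mu$. There are no traps now. We use a horseshoe to normalize an arbitrary conjugacy by a power of the map, and then show that the normalized conjugacies are equicontinuous.

\subsection{A horseshoe}

Fix a compactly supported area-preserving diffeomorphism $H$ of $\mathbb R^2$ such that
$$H(x,y)=\big(10(x-c),\ c+y/10\big)\quad\text{on }[c-\tfrac25,c+\tfrac25]\times[-4,4],\qquad c=-2,0,2.$$
To obtain it, move the three rectangles far apart, deform them linearly and bring them back. A dense set of conservative homeomorphisms have arbitrarily small periodic disks, with disjoint iterates and with the identity as return map. This follows by closing a recurrent orbit and applying the local modification theorem \cite{DF}, \cite[Chapter 3]{Gui}. Compose such a map with a rescaled copy of $H$ supported in the disk. We get disjoint open sets $\cU$, with dense union in $\Homeo(S,\mu)$, each equipped with a chart and an integer $p\geqslant1$ such that, for $g\in\cU$ and $G=g^p$, the map $G^{\pm1}$ is within $1/100$ of $H^{\pm1}$ on $[-4,4]^2$.

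Fix one such $\cU$, and let $K$ and $Q$ be the squares of (F4) in its chart. A set is \emph{horizontal} if it contains a continuum in $Q$ whose projection to the $x$-axis contains $[1,3]$ or $[-3,-1]$. \emph{Vertical} sets are defined with the $y$-axis.

\begin{lemma}\label{le:horse}
Let $g\in\cU$ and $G=g^p$.
\begin{itemize}
\item[(a)] A continuum meeting $K$ and $S\setminus\inte Q$ is horizontal or vertical.
\item[(b)] If $C$ is horizontal and $C'$ is vertical, then $G(C)$ is horizontal, $G^{-1}(C')$ is vertical, and $G^2(C)\cup G^{-2}(C')$ contains a frame.
\item[(c)] Every open cover of $S$ has a member with a vertical $G$-iterate and a member with a horizontal $G$-iterate.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), take a subcontinuum in $Q$ joining $K$ to $\partial Q$.

If a continuum in $Q$ crosses the strip $|x-c|\leqslant2/5$, then by (F3) its image under $G$ contains a continuum in $Q\cap\{|y-c|<1/2\}$ joining the vertical sides of $Q$. The latter crosses all three strips. Together with the symmetric statement for $G^{-1}$, this proves (b).

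Apply the same observation repeatedly with $c=0$, starting from the top side of $Q$. We find a point $u$ on that side whose forward $G$-orbit stays in $[-\frac25,\frac25]\times[-3,3]$. Along this orbit $|y_{j+1}|\leqslant|y_j|/10+1/100$, so the $\omega$-limit set of $u$ lies in $K$. Let $B$ be a closed ball about a point of this set, contained in a member of the cover and too small to be horizontal. Take $j\geqslant0$ with $G^j(u)\in B$. The continuum $G^{-j}(B)$ contains $u$ and meets $K$. By (b) it is not horizontal, so by (a) it is vertical. The other half of (c) is symmetric.
\end{proof}

\begin{lemma}\label{le:normal}
Suppose that $f_k\to f$ in $\Homeo(S,\mu)$, that $g_k\in\cU$, and that $h_kf_k=g_kh_k$. There are $\delta>0$ and integers $m_k$ such that no closed $\delta$-ball has a horizontal or vertical image under $h_kf_k^{pm_k}$.
\end{lemma}

\begin{proof}
Let $\kappa=\min\{\mu(K),\mu(S\setminus Q)\}$. By (F4), a connected open set which misses a frame has area at most $1-\kappa$. Choose $\rho>0$ so that the complement of any two closed $\rho$-balls contains a connected open set of area greater than $1-\kappa$. Choose $\delta$ so that all the maps $f_k^{2p}$ and $f_k^{-3p}$ send closed $\delta$-balls into $\rho$-balls.

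Fix $k$ and put $G=g_k^p$. Let $\Lambda^+$ be the set of $m\in\mathbb Z$ such that $G^mh_k(B)$ is horizontal for some closed $\delta$-ball $B$, and define $\Lambda^-$ likewise with vertical sets. By Lemma~\ref{le:horse}, both are non-empty, $\Lambda^++1\subset\Lambda^+$ and $\Lambda^--1\subset\Lambda^-$. If they covered $\mathbb Z$, there would be $m\in\Lambda^+$ with $m-1\in\Lambda^-$. For the corresponding balls $B$ and $B'$, the set
$$G^{m+2}h_k(B)\,\cup\,G^{m-3}h_k(B')=G^mh_k\big(f_k^{2p}(B)\cup f_k^{-3p}(B')\big)$$
would contain a frame. But $G^mh_k$ preserves area, so the complement of this set contains a connected open set of area greater than $1-\kappa$. This is a contradiction. Take $m_k\notin\Lambda^+\cup\Lambda^-$.
\end{proof}

\subsection{Stretching continua}

\begin{lemma}\label{le:stretch}
For generic $g\in\cU$, every continuum with more than one point has an iterate which meets both $\inte K$ and $S\setminus Q$.
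\end{lemma}

\begin{proof}
Countably many small round annuli suffice to ensure that every such continuum joins the two boundary circles of one of them. Fix an annulus. The continua joining its boundary circles form a compact family, so the set of $g$ for which they all have the required iterate is open. We show that it is dense.

Weakly mixing maps are dense \cite{KS,Gui}; let $g\in\cU$ be one. Draw three disjoint chains winding once around the annulus. Each chain is a cyclic sequence of an even number of very short smooth arcs, in which consecutive arcs cross transversally and the others are disjoint. Give the arcs alternating signs. A continuum joining the boundary circles meets all three chains, so it meets two arcs of the same sign.

All Cartesian powers of $g$ are ergodic. After moving the arcs slightly, we can therefore choose a point $u_W$ on each arc $W$ so that the tuple $(u_W)$ has dense forward and backward orbits. Then there is $n$ such that, for any distinct arcs $W,W'$ of the same sign $\pm$,
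$$g^{\pm j}(u_W)\in\inte K\quad\text{and}\quad g^{\pm j}(u_{W'})\notin Q\qquad\text{for some }1\leqslant j\leqslant n.$$
The orbits of the points $u_W$ are infinite and disjoint. Move the arcs again, keeping these points, so that they avoid all the points $g^j(u_W)$ with $0<|j|\leqslant n$.

Let $s^\pm$ be an area-preserving diffeomorphism which sends each arc $W$ of sign $\pm$ very close to $u_W$. We take it supported in thin disjoint neighborhoods of these arcs which avoid the same finite set of points. (In area-preserving coordinates in which $W$ lies on an axis and $u_W$ is the origin, use the flow of a cut-off of the Hamiltonian $xy$.) The map $g'=(s^-)^{-1}g\,s^+$ is close to $g$ because the arcs are short. For an arc $W$ of sign $\pm$ and $1\leqslant j\leqslant n$, the set $(g')^{\pm j}(W)=g^{\pm j}s^\pm(W)$ is very close to $g^{\pm j}(u_W)$. So $g'$ has the required property.
\end{proof}

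Let $\mathfrak R_0$ be the union, over all the sets $\cU$, of the maps which satisfy the conclusion of Lemma~\ref{le:stretch}. It is residual in $\Homeo(S,\mu)$.

\begin{proposition}\label{prop:equi}
Suppose that $f_k\to f$, that $g_k\to g\in\mathfrak R_0$, and that $h_kf_k=g_kh_k$. There are integers $m_k$ such that the sequence $(h_kf_k^{m_k})$ is equicontinuous.
\end{proposition}

\begin{proof}
We may assume that all the $g_k$ lie in the set $\cU$ which contains $g$. Replace $h_k$ by the map given by Lemma~\ref{le:normal}. If the new sequence is not equicontinuous then, along a subsequence, there are closed balls $B_k$ with radii tending to zero such that $h_k(B_k)$ converges to a continuum $C$ with more than one point. Some $g^j(C)$ meets both $\inte K$ and $S\setminus Q$. For large $k$ the same holds for $g_k^jh_k(B_k)=h_k(f_k^j(B_k))$, so this set is horizontal or vertical. But $f_k^j(B_k)$ lies in a $\delta$-ball for large $k$, which contradicts Lemma~\ref{le:normal}.
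\end{proof}

\subsection{Construction of the invariant}

Let $f,g\in\mathfrak R_0$ and $g_k=h_kfh_k^{-1}\to g$. By Proposition~\ref{prop:equi}, after composing $h_k$ with powers of $f$ we may assume that $(h_k)$ is equicontinuous. Now apply the proposition to the conjugacies $h_k^{-1}$ between $g_k$ and $f$. It gives integers $n_k$ such that the maps $h_k^{-1}g_k^{n_k}=f^{n_k}h_k^{-1}$ are equicontinuous. Composing the two sequences, we find that $(f^{n_k})$ is equicontinuous.

This forces $(n_k)$ to be bounded. Indeed, by Lemma~\ref{le:horse}(b) and (c) for $f$, there are arbitrarily small balls whose images under $f^{pj}$ are horizontal for all large $j$. So no sequence of powers with exponents tending to $+\infty$ is equicontinuous, and vertical sets exclude exponents tending to $-\infty$. Hence $(h_k^{-1})$ is equicontinuous as well. By the Arzel\`a--Ascoli theorem, a subsequence of $(h_k)$ converges in $\Homeo(S,\mu)$, and its limit is a conjugacy between $f$ and $g$. This proves that (b) implies (a), and also the last statement of Theorem~\ref{thm:B}.

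Finally, let $(\cB_n)_{n\geqslant1}$ be a basis of $\Homeo(S,\mu)$ and let $\cB_n^*$ be the open set of all conjugates of members of $\cB_n$. Define
$$\Phi(f)=\sum_{n\,:\,f\in\cB_n^*}3^{-n},\qquad\mathfrak R_\mu=\mathfrak R_0\setminus\bigcup_n\partial\cB_n^*.$$
The set $\mathfrak R_\mu$ is residual and $\Phi$ is continuous on it. We have $\Phi(f)=\Phi(g)$ exactly when the conjugacy classes of $f$ and $g$ have the same closure. So (a) implies (c), and (c) implies (b).\qed

\begin{remark}
The invariant of Theorem~\ref{thm:B} is nowhere locally constant, because the conjugacy class of each $g\in\mathfrak R_0$ is nowhere dense. Otherwise it would accumulate on a map $f$ with a power equal to the identity on a closed disk $B$. Proposition~\ref{prop:equi} would then give a continuous $\mu$-preserving map $h$ with $hf=gh$. A power of $g$ would be the identity on the continuum $h(B)$, which has positive area, and its small subcontinua would contradict Lemma~\ref{le:stretch}.
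\end{remark}

\end{document}
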